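\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\bs}{\mathbf s}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sys}{sys}

\begin{document}
\title[Tensors and representations on covers of moduli space]
{Holomorphic tensors and linear representations\\ on finite covers of moduli space in high genus}
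\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no finite unramified cover of the moduli space of curves of genus $g$ carries a nonzero holomorphic covariant tensor of degree between $1$ and $cg$, where $c>0$ is universal. The linear order is optimal. It follows that, for every finite index subgroup of the mapping class group, complex representations of dimension at most $\sqrt{cg}$ have finite image, and semisimple representations of dimension at most $cg$ are rigid. The proof uses a pretrace formula and the Benjamini--Schramm convergence of random hyperbolic surfaces to reduce the question to a differential inequality in the hyperbolic plane.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting and motivation}

This article concerns the finite index subgroups $\Gamma$ of the mapping class group $\Mod_g$ of a closed oriented surface of genus $g$, and the corresponding covers $\cT_g/\Gamma$ of the moduli space $\cM_g=\cT_g/\Mod_g$. We ask how small the dimension of a representation $\Gamma\to\GL_r(\CC)$ with infinite image can be.

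The action on homology has dimension $2g$. For $\Gamma=\Mod_g$, Funar \cite{Funar} gave a lower bound of order $\sqrt g$, and Franks--Handel \cite{FH} and Korkmaz \cite{Korkmaz} showed that $2g$ is optimal when $g\geq3$. Their arguments rest on relations between Dehn twists which are lost in a subgroup. For arbitrary $\Gamma$ we know of no lower bound in the literature. Already the case $r=1$ is a question of Ivanov; see \cite{Hain,EH} for special subgroups and \cite{Putman} for a recent discussion. The closest result is due to Landesman--Litt \cite{LL}, and concerns the surface group instead: its representations of rank less than $\sqrt{g+1}$ with finite mapping class group orbit have finite image.

We obtain a lower bound of order $\sqrt g$ for all $\Gamma$ at once, by studying holomorphic tensors on $\cT_g/\Gamma$. Our starting point is the work of Monk--Stan \cite{MS} on Dirac operators, which builds on \cite{Monk}. They observe that, on a typical surface for the Weil--Petersson probability measure $\PP_g$, the geometric side of a pretrace formula is negligible, uniformly in the spin structure. Here the cover and the tensor take the place of the spin structure. We use three properties of $\PP_g$ in high genus:
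\begin{itemize}
\item most points of a typical surface have large injectivity radius;
\item a typical surface has a uniform spectral gap;
\item the systole exceeds any given constant with probability bounded below.
\end{itemize}

\subsection{Vanishing of holomorphic tensors}

A \emph{semipositive $\Gamma$-tensor of degree $N$} is a pair $(s,\varphi)$, where $s\neq0$ is a holomorphic section of $(\Omega^1_{\cT_g})^{\otimes N}$ and $\varphi\not\equiv-\infty$ is a plurisubharmonic function on $\cT_g$, such that for every $\gamma\in\Gamma$
\[
\gamma^*s=f_\gamma\, s,\qquad \varphi\circ\gamma=\varphi-\log|f_\gamma|
\]
for some nowhere vanishing holomorphic function $f_\gamma$. This describes a line bundle on $\cT_g/\Gamma$, with a singular metric of semipositive curvature, mapping nontrivially to $(\Omega^1)^{\otimes N}$. Invariant tensors correspond to $\varphi=0$. No condition is imposed at infinity.

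\begin{theorem}\label{main}
There is a constant $0<c\leq1/6$ such that, for any $g\geq2$ and any finite index subgroup $\Gamma<\Mod_g$, every semipositive $\Gamma$-tensor of degree $N\geq1$ satisfies $N>cg$. In particular, $\cT_g/\Gamma$ has no nonzero holomorphic $N$-form or symmetric differential of degree $N$ for $1\leq N\leq cg$.
\end{theorem}

For Siegel modular varieties, vanishing theorems of this kind go back to Weissauer \cite{Weissauer}, and Klingler \cite{Klingler} proved one for certain ball quotients. Both use the homogeneity of the universal cover, which fails for $\cT_g$. On the moduli space of curves, the case of $1$-forms on $\cM_g$ and on some of its covers is treated in \cite{FPT,FNPT}. Our proof is by contradiction and gives no value for $c$.

\subsection{Optimality}

The range in Theorem \ref{main} has the correct order, by a classical construction.

\begin{proposition}\label{sharp}
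The level $4$ cover of $\cM_g$ carries a nonzero holomorphic symmetric differential of degree $g$.
\end{proposition}

\subsection{Applications}

Our main application answers the question above.

\begin{theorem}\label{linear}
Let $\Gamma<\Mod_g$ be any finite index subgroup.
\begin{enumerate}
\item If $r\leq\sqrt{cg}$, every homomorphism $\Gamma\to\GL_r(\CC)$ has finite image.
\item If $r\leq cg$, there are only finitely many conjugacy classes of semisimple representations $\Gamma\to\GL_r(\CC)$.
\end{enumerate}
\end{theorem}

The first statement is not a formal consequence of the vanishing of first cohomology with unitary coefficients, as the group $\mathrm{SL}_3(\mathbb Z)$ shows. We do not know whether $\sqrt{cg}$ can be replaced by a linear function of $g$. Passing from tensors to representations is an idea of Arapura \cite{Arapura}, Zuo \cite{Zuo} and Klingler \cite{Klingler}, and our use of integrality follows \cite{LL}.

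We also rule out fibrations over small bases.

\begin{corollary}\label{fibration}
If $\cT_g/\Gamma$ has a dominant rational map to a smooth projective variety $Y$ which is not uniruled, then $\dim Y=0$ or $\dim Y>cg$.
\end{corollary}

\section{Preliminaries}

From now on $g\geq6$ and $n=3g-3$. Implied constants do not depend on $g$, $\Gamma$ or the tensor. The disc $\DD$ carries the hyperbolic metric $\varrho|d\zeta|^2$, where $\varrho=4(1-|\zeta|^2)^{-2}$, and $\Delta\geq0$ is the Laplacian. The Green kernel of $\Delta+2$ on $\DD$ is positive, integrable, and comparable to $e^{-2r}$ at distance $r\geq1$. We set $dd^c=\frac i\pi\partial\bar\partial$. For a $(1,1)$-form $\alpha$ and a real tangent vector $Y$ we write $\alpha[Y]=\alpha(Y,JY)$.

\subsection{The universal curve}

\subsubsection{Horizontal lifts}

Let $\cC\to\cT_g$ be the universal curve and $\cC^k$ its $k$-fold fibre product. Let $K$ be the relative canonical bundle with the hyperbolic metric, $\nabla$ its Chern connection and $\psi$ its Chern form. Cotangent vectors at $X\in\cT_g$ are holomorphic quadratic differentials $q$, and tangent vectors are harmonic Beltrami differentials $\nu=\bar q/\varrho$. We use the following facts \cite{Ahlfors,WolpertChern,Schumacher}.
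\begin{itemize}
\item The form $\psi$ is semipositive and restricts to $\frac1{2\pi}$ times the area form on fibres. The fibre integral $\omega$ of $\psi^2$ is a universal multiple of the Weil--Petersson form.
\item A tangent vector $\nu$ has a unique lift $Y_\nu$ along $X$ which is $\psi$-orthogonal to $X$. These \emph{horizontal lifts} preserve area and satisfy $JY_\nu=Y_{i\nu}$. The function $\psi[Y_\nu]$ is a universal positive multiple of $(\Delta+2)^{-1}|\nu|^2$.
\item Let $f_t$ be the quasiconformal self-map of $\DD$ with Beltrami coefficient $t\nu$, $f_t(0)=0$ and $\partial f_t(0)>0$. The horizontal lift conjugates the Fuchsian group by $f_t$ and moves points with velocity $Z_\nu=\dot f_0$. This field preserves hyperbolic area and satisfies $\bar\partial Z_\nu=\nu$, $Z_\nu(0)=\partial Z_\nu(0)=0$ and $\sup|Z_\nu|=\cO(\|\nu\|_\infty)$.
\item In Bers coordinates centred at $X$, the first derivatives of the Weil--Petersson metric vanish at $X$.
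\end{itemize}

\begin{lemma}\label{variation}
Let $q$ be a holomorphic $1$-form near $X\in\cT_g$, and let $\dot q_\nu$ be the derivative of $(q_t\circ f_t)(\partial f_t)^2$ at $t=0$. Then $\dot q_\nu$ is a smooth quadratic differential on $X$ with $\bar\partial\dot q_\nu=\nu\nabla q$. For harmonic $\nu'$, the integral $\int_X\dot q_\nu\,\nu'$ is the derivative along $\nu$ of the $\nu'$-component of $q$ in Bers coordinates. In particular $\dot q_\nu$ is complex linear in $\nu$.
\end{lemma}

\begin{proof}
The differential $(q_t\circ f_t)(\partial f_t)^2$ is automorphic for the initial group. By a change of variables, its pairing with $\nu'$ is the stated component of $q$. We have $\dot q_\nu=\partial_tq_t+Z_\nu\,\partial q+2(\partial Z_\nu)q$. Applying $\bar\partial$ and using $\partial\nu=-\nu\,\partial\log\varrho$ gives $\nu\nabla q$. These two properties determine $\dot q_\nu$, and both are complex linear in $\nu$.
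\end{proof}

\subsubsection{Averaging over points}

Let $y$ be one of the points in a fibre product. Averaging over $y\in X$ extends to currents by $\alpha\mapsto\frac1{2g-2}\int_y\alpha\wedge\psi_y$. Since $\psi$ is closed and semipositive, this operation commutes with $dd^c$ and preserves positivity. It fixes currents independent of $y$, and
\begin{equation}\label{push}
\psi_y\longmapsto\frac{\omega}{2g-2},\qquad [z=y]\longmapsto\frac{\psi_z}{2g-2}.
\end{equation}
Suppose that a $(1,1)$-form $\alpha$ is averaged over several points $y$. Lift a vector $Y$ horizontally at these points, and let $e_y$ be a unit vertical vector at $y$. All the forms $\psi_y$ are diagonal in the basis $(Y,(e_y)_y)$. Hence the average of $\alpha$, evaluated on $Y$, is the mean of
\begin{equation}\label{pushform}
\alpha[Y]+2\pi\sum_y\psi_y[Y]\,\alpha[e_y].
\end{equation}

\subsection{The Hodge bundle}

Let $\lambda$ and $\delta$ be the Hodge and boundary classes on $\overline{\cM}_g$. Let $\cM_g^*$ be the normalised Satake compactification. Its boundary has codimension at least $2$, and a multiple of $\lambda$ is pulled back from an ample line bundle under $\overline{\cM}_g\to\cM_g^*$ \cite{HM}.

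\begin{lemma}\label{mass}
Let $U\in L^1_{\rm loc}(\cM_g)$ and $\varepsilon>0$. If $R=dd^cU+\varepsilon\omega\geq0$, then
\[
\int_{\cM_g}R\wedge\omega^{n-1}\leq12\varepsilon\int_{\cM_g}\omega^n .
\]
\end{lemma}

\begin{proof}
The form $\omega$ extends to a positive current on $\overline{\cM}_g$, with continuous potentials, in the ample class $\kappa=12\lambda-\delta$ \cite{WolpertPositive}. Thus $R/\varepsilon$ is the curvature of a singular metric on $12\lambda$ over $\cM_g$. On a normal complex space, plurisubharmonic functions extend across analytic sets of codimension at least $2$ \cite{GR}. So this metric extends to $\cM_g^*$, and $R$ extends to a closed positive current of class $12\varepsilon\lambda$ on $\overline{\cM}_g$. Its Bedford--Taylor product with $\omega^{n-1}$ is a positive measure of mass $12\varepsilon\,\lambda\cdot\kappa^{n-1}$. Finally $\kappa-\lambda=11\lambda-\delta$ is nef \cite{CH}, so $\lambda\cdot\kappa^{n-1}\leq\kappa^n=\int_{\cM_g}\omega^n$.
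\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $\tau$ be the period matrix and $\vartheta(\tau)$ the Riemann theta constant. In level $4$, the function $\vartheta^4$ has weight $2$ and $\det(d\tau)$ has weight $-2$, so their product is invariant. The function $\vartheta$ is not identically zero on Jacobians. On a sum of Schiffer variations at $g$ general points, $d\tau$ is a sum of squares of $g$ independent linear forms. Hence $\det(d\tau)\neq0$.
\end{proof}

\subsection{The pretrace formula and Schiffer variations}

Let $\cF$ be the moduli space of \emph{frames}, that is, of surfaces $X$ with a unit tangent vector. We equip it with the probability measure given by $\PP_g$ and the normalised Liouville measure, and write $\EE$ for the expectation. A frame $x$ determines a Fuchsian group $G_x$ with $X=G_x\backslash\DD$, the frame being the positive real direction at $0$. Set $d_\gamma=d(0,\gamma0)$ and $\rho(x)=\min_{\gamma\neq1}d_\gamma$.

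Let $(q_a)$ be an orthonormal basis of quadratic differentials for the norm $\int|q|^2/\varrho$. The pretrace formula for the projection onto their span reads \cite{Kra}
\begin{equation}\label{pretrace}
\sum_a q_a(\zeta)\overline{q_a(\zeta')}=\frac{12}\pi\sum_{\gamma\in G_x}\frac{\gamma'(\zeta)^2}{(1-\gamma(\zeta)\overline{\zeta'})^4}.
\end{equation}
The identity contributes the constant $3/(4\pi)$ to the density $B=\sum_a|q_a|^2/\varrho^2$.

We attach to $x$ a Beltrami differential, a vector field and a function:
\[
\nu_x=3(1-|\zeta|^2)^2\sum_\gamma\overline{\gamma'(\zeta)}^{\,2},\qquad
V_x=\sum_\gamma\gamma_*\Big(\frac{(1-|\zeta|^2)^3}{\zeta}\,\partial_\zeta\Big),\qquad
\beta_x=(\Delta+2)^{-1}|\nu_x|^2 .
\]
Unfolding gives $\int_Xq\,\nu_x=\pi q(0)$, so $\nu_x$ represents the Schiffer variation at the base point $z$ of $x$. The mean of $|q(0)|^2$ over the frames of $X$ is a universal multiple of $\|q\|^2/(g-1)$. By diagonalisation, every semipositive $(1,1)$-form $\alpha$ at $X$ therefore satisfies
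\begin{equation}\label{trace}
\text{mean of }\alpha[\nu_x]\text{ over the frames of }X=\cO(\tr_\omega\alpha/g).
\end{equation}

We have $\bar\partial V_x=\pi\delta_z-\nu_x$. Adding $V_x$ to the horizontal lift of $\nu_x$ thus gives the unique meromorphic lift along $X$ with vertical polar part $\zeta^{-1}\partial_\zeta$ at $z$. Let $D_z$ be the Lie derivative along this lift. It depends holomorphically on $(X,z)$, as a quadratic differential in $z$. Lie and covariant derivatives agree along horizontal lifts. So, for a holomorphic section $\sigma$ of $\bigotimes_yK_y^2$ on a fibre product,
\begin{equation}\label{Dz}
D_z\sigma=\nabla_{Y_{\nu_x}}\sigma+\sum_y\big(V_x(y)\nabla_y\sigma+2\,\nabla V_x(y)\,\sigma\big).
\end{equation}
In particular $D_z\sigma$ has at most a double pole at $z=y$, with leading term $-2\sigma/(z-y)^2$.

\subsection{Random hyperbolic surfaces}

\begin{theorem}\label{random}
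The following hold as $g\to\infty$.
\begin{enumerate}
\item $\rho(x)\to\infty$ in probability on $\cF$ \cite{Monk}.
\item There is $0<\lambda_*<1$ such that $\PP_g(\lambda_1(X)\geq\lambda_*)\to1$ \cite{Mirzakhani}.
\item For every $\ell>0$, $\PP_g(\sys X\geq\ell)$ has a positive limit \cite{MP}.
\end{enumerate}
\end{theorem}

If $\sys X\geq4$, comparing areas gives $\#\{\gamma:d(\zeta,\gamma\zeta')\leq j\}=\cO(e^j)$. Hence $B$, $\nu_x$ and $\beta_x$ are uniformly bounded, and
\begin{equation}\label{tail}
\sum_{\gamma\neq1}d_\gamma\, e^{-2d_\gamma}=\cO(e^{-\rho(x)/2}).
\end{equation}
The identity term $\nu_0=3(1-|\zeta|^2)^2$ exceeds $3/2$ on the hyperbolic ball of radius $1$ about $0$. We fix $L\geq4$ so large that $|\nu_x|\geq1$ on this ball whenever $\sys X\geq L$. For such $X$ the lower bound on the Green kernel gives
\begin{equation}\label{betalower}
\sum_\gamma e^{-2d(0,\gamma\zeta)}=\cO(\beta_x(\zeta)).
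\end{equation}

\section{Outline of the proof and first estimates}

Suppose that Theorem \ref{main} is false. Then there is a sequence of genera $g\to\infty$, subgroups $\Gamma$ and semipositive tensors $(s,\varphi)$ of degrees $N\geq1$ such that
\[
\varepsilon:=\frac{N+2}{g-1}\longrightarrow0.
\]
All limits are taken along this sequence, and we pass to subsequences freely.

\subsection{The Wronskian}

View $s$ as a section $s(p,y_2,\dots,y_N)$ on $\cC^N$, a quadratic differential in each variable. We sample the first variable at four points. With $\mathbf y=(y_2,\dots,y_N)$, put
\[
\bs=\big(s(p_i,\mathbf y)\big)_{0\leq i\leq3},\qquad
\bs'=\big(s(p_i,\mathbf y)\big)_{1\leq i\leq3},\qquad
W=\bs\wedge D_z\bs .
\]
These are sections of direct sums of line bundles, measured with hyperbolic norms. The \emph{Wronskian} $W$ is meromorphic, with at most double poles where $z$ meets another point. If $s$ is multiplied by a holomorphic function $f$ on $\cT_g$, then $W$ is multiplied by $f^2$.

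We call $p_1,p_2,p_3,y_2,\dots,y_N$ the \emph{auxiliary points}. Let $\Av$ denote the average over these $N+2$ points and over the cosets of $\Gamma$ in $\Mod_g$. For $T\geq2$, define
\[
U=\Av\big(\log|\bs'|+\varphi\big),\qquad
G=\Av\log\frac{|\bs|}{|\bs'|},\qquad
F_T=\Av\,\frac12\log\Big(e^{-2T}+\frac{|W|^2}{|\bs'|^4}\Big).
\]
These are locally integrable, $\Mod_g$-invariant functions of $X$, of $(X,p_0)$ and of $(X,z,p_0)$ respectively. The cover has disappeared, which is why our bounds are uniform in $\Gamma$.

\subsection{Outline of the proof}

We study the limit $m_T(d)$ of the mean of $F_T$ over pairs $(z,p_0)$ at distance $d$ on a random surface.
\begin{itemize}
\item In the rest of this section we bound $dd^cG$ and $dd^cF_T$ from below.
\item In Section \ref{s:kernel} we show that such inequalities survive averaging over $\cM_g$ and become inequalities in $\DD$. This is where Benjamini--Schramm convergence is used.
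\item In Section \ref{s:wronskian} the inequality for $G$ shows that $W$ is small when $d$ is large. The inequality for $F_T$, together with the pole of $W$, shows that it is not.
\end{itemize}
The argument was suggested by the action of the Virasoro algebra on moduli spaces \cite{BS} and by the triviality of its unitary highest weight modules of central charge zero \cite{Gomes}. Neither result is used.

\subsection{Curvature inequalities}

Away from the zeros of $\bs$, the form $dd^c\log|\bs|$ is the sum of a curvature term and a semipositive form $\Phi$, where $\Phi[Y]$ is a universal multiple of $|\bs\wedge\nabla_Y\bs|^2/|\bs|^4$.

\begin{lemma}\label{curvature}
The current $R=dd^cU+\varepsilon\omega$ is positive, and $\EE\,R[\nu_x]=\cO(\varepsilon)$. Moreover,
\begin{align}
dd^cG&\geq\Av\Phi-2\psi_{p_0}-R,\label{ineqG}\\
dd^cF_T&\geq-(2+\varepsilon)\psi_z-4\psi_{p_0}-2R-2[z=p_0].\label{ineqF}
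\end{align}
\end{lemma}

\begin{proof}
Let $y$ run over the auxiliary points and set $\Psi=\sum_y\psi_y$. If $\sigma\neq0$ is a holomorphic section of a direct sum of line bundles with Chern forms at most $\Theta$, then $dd^c\log|\sigma|\geq-\Theta$. As $\varphi$ is plurisubharmonic, this gives
\[
dd^c(\log|\bs'|+\varphi)\geq-2\Psi,\qquad dd^c(\log|\bs|+\varphi)\geq\Phi-2\psi_{p_0}-2\Psi,
\]
where in the second inequality we kept the term $\Phi$. For the meromorphic section $\sigma=(W,e^{-T}\bs'\otimes\bs')$ it gives
\[
dd^c(\log|\sigma|+2\varphi)\geq-2\psi_z-4\psi_{p_0}-4\Psi-2[z=p_0]-2\sum_y[z=y].
\]
The averages of these three functions are $U$, $G+U$ and $F_T+2U$. The inequalities now follow from \eqref{push}. The bound on $\EE\,R[\nu_x]$ follows from \eqref{trace} and Lemma \ref{mass}.
\end{proof}

\subsection{Values of a quadratic differential}

\begin{lemma}\label{values}
Suppose that $\lambda_1(X)$ is bounded below by a positive constant and that $s(\cdot,\mathbf y)\neq0$ on $X$. For independent uniform points $p_0,\dots,p_3$ and $t\geq1$,
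\[
\PP\big(|\bs|>e^t|\bs'|\big)=\cO(t^{-3}),\qquad
\PP\big(|s(p_0,\mathbf y)|<e^{-t}|\bs'|\big)=\cO(t^{-1}).
\]
In particular $\log(|\bs|/|\bs'|)$ is bounded in $L^2$.
\end{lemma}

\begin{proof}
Let $u$ be $\log|s(\cdot,\mathbf y)|$ minus its median. Then $\Delta u=2$ away from the zeros. For $v=\min((u-a)_+,t)$, integration by parts gives $\int|\nabla v|^2=2\int v$. The Poincar\'e inequality then yields
\[
t^2\,\PP(u\leq a)\,\PP(u\geq a+t)\leq\operatorname{Var}(v)\leq\frac{2t}{\lambda_1}\,\PP(u>a).
\]
With $a=-t$ we get $\PP(u\leq-t)\leq4/(\lambda_1t)$. With $a\geq0$ and $t=8/\lambda_1$ we see that the upper tail of $u$ decays exponentially. Both claims follow by independence.
\end{proof}

\section{Control of the kernel terms}\label{s:kernel}

\subsection{The Levi form along Schiffer variations}

Let $Z_1,Z_2$ be the fields $Z_\nu$ for $\nu=\nu_x$ and $\nu=i\nu_x$. Conjugating $G_x$ by the corresponding maps $f_t$ defines smooth vector fields $\xi_1,\xi_2$ on $\cF$. Let $\delta_1,\delta_2$ be their divergences. For $k\leq2$ we pull back functions and currents by the submersion $\Pi:\cF\times\DD^k\to\cC^k/\Mod_g$. The fields
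\[
Y_i=\xi_i+\sum_{j=1}^kZ_i(\zeta_j)
\]
project under $\Pi$ to the horizontal lifts of $\nu_x$ and $i\nu_x$. Their divergences, with hyperbolic area on $\DD$, are again $\delta_i$.

\begin{lemma}\label{levi}
There are universal constants $C_1,C_2$ such that, for every function $F$ on $\cC^k/\Mod_g$,
\[
2\pi\,dd^cF[\Pi_*Y_1]=\cL F:=Y_1^2F+Y_2^2F+C_1\sum_j\operatorname{grad}\beta_x(\zeta_j)\cdot\operatorname{grad}_jF,
\]
and such that $\delta_1-i\delta_2=C_2\,\big(\nabla\partial(\Delta+2)^{-1}B\big)(0)$.
\end{lemma}

\begin{proof}
We have $2\pi\,dd^cF=-d(dF\circ J)$ and $\Pi_*Y_2=J\Pi_*Y_1$. Cartan's formula therefore gives
\[
2\pi\,dd^cF[\Pi_*Y_1]=Y_1^2F+Y_2^2F+dF\big(J\Pi_*[Y_1,Y_2]\big).
\]
Put $\xi=\frac12(\xi_1-i\xi_2)$. If $f$ is holomorphic on $\cT_g$ and $q=df$, then $\bar\xi f=0$ and $\xi f=\pi q(0)$. The derivative of $q(0)$ along $\nu$ is $\dot q_\nu(0)$, which is complex linear in $\nu$ by Lemma \ref{variation}. So $\bar\xi\xi f=0$. It follows that $[\xi_1,\xi_2]$ projects to zero in $\cT_g$, and $\Pi_*[Y_1,Y_2]$ is just the curvature of the horizontal distribution. Since $d\psi=0$, this curvature is, up to sign, the Hamiltonian field of $\psi[Y_{\nu_x}]$ on each fibre. Applying $J$ turns it into a multiple of $\operatorname{grad}\beta_x$.

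For the divergence, take Bers coordinates $t_a$ associated with $\nu_a=\bar q_a/\varrho$, and extend $q_a$ as $dt_a$. Then $\xi=\pi\sum_aq_a(0)\,\partial_{t_a}$, with $\partial_{t_a}$ lifted horizontally to $\cF$. These lifts preserve the Liouville measure of the fibres, so they are divergence free at the centre. Hence $\operatorname{div}\xi=\pi Q(0)$, where $Q=\sum_a(\dot q_a)_{\nu_a}$. By Lemma \ref{variation}, $Q$ is orthogonal to holomorphic differentials and
\[
\bar\partial Q=\sum_a\nu_a\nabla q_a=\varrho\,\partial B .
\]
For any smooth function $f$ on $X$, the differential $\nabla\partial f=\varrho\,\partial(\varrho^{-1}\partial f)$ is orthogonal to holomorphic differentials, and $\bar\partial\nabla\partial f=-\frac14\varrho\,\partial(\Delta+2)f$. Therefore $Q=-4\nabla\partial(\Delta+2)^{-1}B$.
\end{proof}

Keeping only the identity in every series gives a model operator on $\DD^k$,
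\[
\cL_0=\sum_{i=1}^2\Big(\sum_jZ_i^0(\zeta_j)\Big)^2+C_1\sum_j\operatorname{grad}\beta_0(\zeta_j)\cdot\operatorname{grad}_j .
\]
Here $\beta_0=(\Delta+2)^{-1}\nu_0^2$ is radial. It is $\cO(e^{-2r})$ at distance $r$ from $0$, and so is its gradient. The fields $Z_1^0,Z_2^0$ are obtained by setting $t=1$ and $t=i$ in
\begin{equation}\label{model}
t\,\frac{1-(1-|\zeta|^2)^3}{\zeta}-\bar t\,\zeta^3 .
\end{equation}
Indeed this field has $\bar\partial$-derivative $t\nu_0$, is tangent to the unit circle, and is normalised at $0$.

\subsection{Kernel estimate}

Consider frames $x$ on surfaces with systole at least $L$. Call a function of $(x,\zeta)$ \emph{negligible} if, for $\zeta$ in any compact set, it is bounded and tends to $0$ as $\rho(x)\to\infty$, uniformly in $g$ and $x$, and if the same holds for all its derivatives in $\zeta$.

\begin{proposition}\label{kernel}
The quantities $Z_i-Z_i^0$, $\xi_jZ_i$, $\beta_x-\beta_0$, $\delta_i$ and $\xi_j\delta_i$ are negligible.
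\end{proposition}

\begin{proof}
For $\gamma\neq1$ and $b=\gamma^{-1}(0)$ we have
\[
\gamma'(\zeta)=-\frac{\gamma(0)}{b}\,\frac{1}{\cosh^2(d_\gamma/2)\,(1-\bar b\zeta)^2}.
\]
Along $\xi_j$, the points $\gamma(0)$ and $b$ move with velocity $Z_j=\cO(1)$. The distance $d_\gamma$ has derivative $\cO(d_\gamma)$, because the variation of the metric is $\cO(\|\nu_x\|_\infty)$. Thus $\gamma'(\zeta)^2$ and its derivative along $\xi_j$ are $\cO(d_\gamma e^{-2d_\gamma})$ on compact sets. By \eqref{tail} and Cauchy's estimates, $\nu_x-\nu_0$ and $\xi_j\nu_x$ are negligible.

The Lie derivative of the hyperbolic metric along $Z_\nu$ is $2\varrho\operatorname{Re}(\bar\nu\,d\zeta^2)$. A field normalised at $0$ is recovered from this tensor by integrating fixed linear differential equations along rays. This gives the claims for $Z_i-Z_i^0$ and $\xi_jZ_i$.

The operator $(\Delta+2)^{-1}$ has an integrable kernel on $\DD$. By elliptic regularity, it preserves the class of negligible functions which are bounded on all of $\DD$ together with their covariant derivatives. This gives the claim for $\beta_x-\beta_0$.

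Finally, the first computation applies to \eqref{pretrace} in a frame at any point of $X$, transported horizontally. It shows that $B-3/(4\pi)$ belongs to the class just described, and so does its derivative $\dot B$ along the horizontal flow. Let $f=(\Delta+2)^{-1}(B-3/(4\pi))$. Then $(\Delta+2)\dot f=\dot B-\dot\Delta f$. The variation of the metric is bounded with all its derivatives, since $\nu_x$ is bounded and harmonic. So $f$ and $\dot f$ are negligible, and Lemma \ref{levi} gives the last two claims.
\end{proof}

\subsection{A smooth cutoff}

\begin{lemma}\label{cutoff}
There are compactly supported $C^2$ functions $\chi,\chi':\cM_g\to[0,1]$, with $\chi'=1$ on the support of $\chi$, such that:
\begin{enumerate}
\item $\liminf\EE\chi>0$;
\item on the support of $\chi'$, $\sys X\geq L$ and $\lambda_1(X)$ is bounded below by a positive constant;
\item $\xi_i\chi$ and $(\xi_1^2+\xi_2^2)\chi$ tend to $0$ in $L^2(\cF)$, and likewise for $\chi'$.
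\end{enumerate}
\end{lemma}

\begin{proof}
Let $t=1+(2/\lambda_*)\log g$, and set
\[
\Sigma=g^{1/10}\big(\tr e^{-t\Delta}-1\big)+\sum_\alpha\big(2L/\ell_\alpha-1\big)_+^{20},
\]
where $\alpha$ runs over primitive closed geodesics. Fix a smooth function $\eta$ with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $\chi'=\eta(\Sigma)$ and $\chi=\eta(2\Sigma)$. If $\sys X\geq2L$ and $\lambda_1\geq\lambda_*$, then $\tr e^{-\Delta}=\cO(g)$ and $\Sigma=\cO(g^{-9/10})$. So (1) follows from Theorem \ref{random}. If $\Sigma\leq1$, then $\sys X\geq L$ and $e^{-t\lambda_1}\leq g^{-1/10}$, which is (2).

By the Selberg trace formula \cite{Buser}, $\tr e^{-t\Delta}$ is a positive constant plus
\[
\frac{e^{-t/4}}{\sqrt{4\pi t}}\sum_\alpha\sum_{m\geq1}\frac{\ell_\alpha\,e^{-(m\ell_\alpha)^2/4t}}{2\sinh(m\ell_\alpha/2)} .
\]
Thus $\Sigma$ is a constant plus $\sum_\alpha f(\ell_\alpha)$. We claim that, where $\Sigma\leq1$,
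\[
\sum_\alpha\big(\ell_\alpha|f'(\ell_\alpha)|+\ell_\alpha^2|f''(\ell_\alpha)|\big)=\cO(g^{1/10}\log^2g).
\]
There are $\cO(ge^\ell)$ closed geodesics of length at most $\ell$. For the second part of $\Sigma$ the claim follows from H\"older's inequality with exponents $10/9$ and $10$. The terms of the heat trace are positive with sum at most $2$, and differentiating those with $m\ell_\alpha\leq10t$ costs a factor $\cO(t^2)$. The other terms contribute $\cO(1)$ by the counting bound.

Wolpert's estimate \cite{WolpertLength} gives $0\leq dd^c\ell_\alpha[\nu]\leq C\int_X|\nu|^2P_\alpha$, where $P_\alpha\geq0$ has integral $\cO(\ell_\alpha)$. Also $|d\ell_\alpha(\nu)|\leq2\ell_\alpha\|\nu\|_\infty$. As $B$ is bounded, the Weil--Petersson norm of $d\ell_\alpha$ and the trace of $dd^c\ell_\alpha$ are $\cO(\ell_\alpha)$. So $|d\chi|$ and the trace norm of $dd^c\chi$ are $\cO(g^{1/4})$. Now $(\xi_1^2+\xi_2^2)\chi=2\pi\,dd^c\chi[\nu_x]$, and $\nu_x$ has bounded Weil--Petersson norm. By \eqref{trace}, the squared $L^2$ norms in (3) are $\cO(g^{-1/2})$. The same applies to $\chi'$.
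\end{proof}

\subsection{Probabilistic estimate}

\begin{proposition}\label{transfer}
Fix $h\in C_c^\infty(\DD^k)$. Let $F$ be a sequence of locally integrable functions on $\cC^k/\Mod_g$ whose pullbacks are bounded in $L^2(\operatorname{supp}\chi\times\operatorname{supp}h)$. Then
\[
\EE\int_{\DD^k}\chi\,h\,\cL F=\int_{\DD^k}(\cL_0^*h)\;\EE[\chi F]+o(1),
\]
where $\cL F$ is a distribution and $\cL_0^*$ is the formal adjoint. The same holds for $\chi'$.
\end{proposition}

\begin{proof}
The left side is the integral of $F$ against
\[
\cL^*(\chi h)=\sum_i(Y_i+\delta_i)^2(\chi h)-C_1\chi\sum_j\operatorname{div}_j\big(h\operatorname{grad}\beta_x(\zeta_j)\big).
\]
The terms in which $\chi$ is differentiated are $h(\xi_1^2+\xi_2^2)\chi$ and bounded multiples of $\xi_i\chi$. They tend to $0$ in $L^2$ by Lemma \ref{cutoff}. By Proposition \ref{kernel}, the remaining terms differ from $\chi\cL_0^*h$ by a negligible function. This tends to $0$ in $L^2$ by Theorem \ref{random}(1). We conclude by the Cauchy--Schwarz inequality.
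\end{proof}

\section{Estimates for the Wronskian}\label{s:wronskian}

Choose a random frame, and let $z,p_0$ be the images in $X$ of two fixed points of $\DD$ at distance $d$. Choose the coset and the auxiliary points uniformly. By invariance of the Liouville measure, the law of this configuration depends only on $d$. We write $\EE_d$ for the expectation. Given $X$, the point $p_0$ is uniform, so Lemma \ref{values} applies on the support of $\chi'$.

\subsection{Decay at large distance}

\begin{proposition}\label{decay}
Let $A=|W|/|\bs|^2$. For every $D\geq1$,
\[
\limsup_{g\to\infty}\int_D^{D+1}\EE_d\big[\chi'A^{1/2}\big]\,\mathrm dd=\cO(e^{-D/2}).
\]
\end{proposition}

\begin{proof}
Let $z$ be the base point of the frame and $p_0$ the image of $\zeta\in\DD$. Take a radial function $h\geq0$, supported where $D-\frac12\leq r\leq D+2$, with $\int h=\cO(1)$ and $h\geq1/\sinh r$ for $D\leq r\leq D+1$. Write $\langle\,\cdot\,\rangle=\EE\int\chi'h\Av(\,\cdot\,)$. By Proposition \ref{kernel} and Theorem \ref{random}(1), $\langle\beta_x(p_0)\rangle=\cO(e^{-2D})+o(1)$.

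By Lemma \ref{values}, Proposition \ref{transfer} applies to $G$. Since $\EE[\chi'G]$ does not depend on $\zeta$, it gives $\EE\int\chi'h\,\cL G=o(1)$. Inserting \eqref{ineqG} and \eqref{pushform}, we get
\[
\Big\langle\Phi[Y_{\nu_x}]+\sum_{y\text{ auxiliary}}\beta_x(y)\,\Phi[e_y]\Big\rangle=\cO(e^{-2D})+o(1).
\]
Integrating $dd^c\log|\bs|\geq\Phi-2\psi_{p_0}$ over $p_0\in X$, with everything else fixed, shows that $\langle\Phi[e_{p_0}]\rangle=\cO(1)$. From now on let $y$ run over $p_0$ and the auxiliary points. By the Cauchy--Schwarz inequality,
\begin{equation}\label{energy}
E:=\Phi[Y_{\nu_x}]+\sum_y\beta_x(y)\,\Phi[e_y]
\qquad\text{satisfies}\qquad
\langle E^{1/2}\rangle=\cO(e^{-D})+o(1).
\end{equation}

Let $j(r)=e^{-2r}(1+r^{-2})$, and let $S$ be the sum of $j(d(0,\tilde y))$ over all lifts $\tilde y\in\DD$ of all the points $y$. The identity term of $V_x$ has norm $2(1-|\zeta|^2)^2/|\zeta|$, and its covariant derivative is $-(1-|\zeta|^2)^2/\zeta^2$. With \eqref{betalower} and the Cauchy--Schwarz inequality, this gives
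\[
\sum_y|\nabla V_x(y)|=\cO(S),\qquad\sum_y\frac{|V_x(y)|^2}{\beta_x(y)}=\cO(S).
\]
Formula \eqref{Dz} then implies
\begin{equation}\label{Abound}
A=\cO\big(\sqrt{(1+S)E}+S\big).
\end{equation}

The lifts of the auxiliary points have intensity $\cO(\varepsilon)$ in $\DD$. The function $j$ is integrable on $\{r\geq1\}$ and $j^{1/2}$ is integrable on $\{r\leq1\}$. So these points contribute $o(1)$ to $\langle S^{1/2}\rangle$. The lift $\zeta$ of $p_0$ contributes $\cO(e^{-D})$. For the other lifts of $p_0$, the integral $\int h(\zeta)\big(\sum_{\gamma\neq1}j(d(0,\gamma\zeta))\big)^{1/2}$ is bounded for fixed $D$ and tends to $0$ as $\rho(x)\to\infty$. Hence $\langle S^{1/2}\rangle=\cO(e^{-D})+o(1)$. The result follows from \eqref{energy}, \eqref{Abound} and the Cauchy--Schwarz inequality.
\end{proof}

Put $H=|\bs|^2/|\bs'|^2\geq1$. Then $F_T$ is the average of
\begin{equation}\label{fT}
f_T=-T+\tfrac12\log\big(1+e^{2T}A^2H^2\big),\qquad -T\leq f_T\leq\log(1+A)+\log H .
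\end{equation}
By Proposition \ref{decay} and Lemma \ref{values}, $F_T$ is bounded in $L^2$ when $X\in\operatorname{supp}\chi$ and $d$ ranges over a compact subset of $[1,\infty)$. For fixed $T$, let $m_T(d)$ be a weak $L^2_{\rm loc}$ limit of $\EE_d[\chi f_T]$. Let $\theta=\lim\EE\chi>0$.

\begin{lemma}\label{bounds}
There is a constant $C$ independent of $T\geq2$ such that:
\begin{enumerate}
\item $\int_1^2m_T\leq C$;
\item $m_T(d)\geq-C\log T$ for almost every $d\in[1,5]$;
\item $\int_D^{D+1}m_T\to-\theta T$ as $D\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point follows from \eqref{fT}. For the third, consider $f_T+T$ under the measure $\int_D^{D+1}\EE_d[\chi\,\cdot\,]\,\mathrm dd$, and let first $g$ and then $D$ tend to infinity. By Proposition \ref{decay} and Lemma \ref{values}, this function stays bounded in $L^2$ and tends to $0$ in measure. So its integral tends to $0$.

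For the second point, we may choose $p_0$ first and then $z$ uniformly on the circle of radius $d$ about it. With probability $1-o(1)$, the ball of radius $6$ about $p_0$ is embedded and contains no auxiliary point. Let $\zeta$ be the disc coordinate of $z$ centred at $p_0$. By \eqref{Dz}, $\zeta^2W(\zeta)$ is then holomorphic on this ball, and its norm at $0$ is a universal positive multiple of $|s(p_0,\mathbf y)|\,|\bs'|$. By subharmonicity, the mean of $f_T$ on the circle is at least
\[
\max\Big(-T,\ \log\frac{|s(p_0,\mathbf y)|}{|\bs'|}-C\Big).
\]
By Lemma \ref{values}, the negative part of this quantity has expectation $\cO(\log T)$. On the exceptional event we use $f_T\geq-T$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $k=2$, with $z,p_0$ the images of $\zeta_1,\zeta_2$. The base point of the frame is now a third point. Evaluate \eqref{ineqF} on $\Pi_*Y_1$, and integrate against $\chi h$, where $h\geq0$ is supported in $\{d(\zeta_1,\zeta_2)>1\}$. The current $[z=p_0]$ contributes nothing, because horizontal lifts are tangent to the diagonal. The current $R$ contributes $o(1)$ by Lemma \ref{curvature}. Propositions \ref{kernel} and \ref{transfer} therefore give
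\begin{equation}\label{limit}
\cL_0\,m_T\big(d(\zeta_1,\zeta_2)\big)\geq-C\big(\beta_0(\zeta_1)+\beta_0(\zeta_2)\big)
\end{equation}
in the sense of distributions. Here and below, constants are independent of $T$.

The left side of \eqref{limit} is a combination of $m_T''$ and $m_T'$ with smooth coefficients. Using $d$ as a coordinate and letting test functions concentrate in the other coordinates, we may restrict \eqref{limit} to a curve of antipodal pairs $(\zeta,-\zeta)$. On such pairs $d=2r$, where $r=d(0,\zeta)$. The fields \eqref{model} and $\operatorname{grad}\beta_0$ are odd, so they preserve the set of antipodal pairs.

Put $M(r)=m_T(2r)$ and $a(r)=2|\zeta|(3-|\zeta|^2)$. The radial velocities of $Z_1^0$ and $Z_2^0$ are $a\cos(2\arg\zeta)$ and $a\sin(2\arg\zeta)$. These fields preserve area, and the sum of their squares acts on radial functions as $(\sinh r)^{-1}\partial_r(a^2\sinh r\,\partial_r)$. So \eqref{limit} becomes
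\[
a^2M''+b\,M'\geq-Ce^{-2r}\quad(r>\tfrac12),\qquad b=2aa'+a^2\coth r+C_1\beta_0' .
\]
We have $a\to4$ and $b/a^2=1+\cO(e^{-r})$. Hence the equation $a^2\tau''+b\tau'=0$ has a solution $\tau$ with $\tau'$ comparable to $e^{-r}$. In the variable $\tau$, which ranges over a \emph{bounded} interval, the inequality reads $d^2M/d\tau^2\geq-C$. Thus $M$ differs from a convex function of $\tau$ by a function bounded independently of $T$.

By Lemma \ref{bounds}, $M\leq C$ at some point of $(\frac12,1)$ and $M(2)\geq-C\log T$. Convexity then gives $M(r)\geq-C'\log T$ for all $r\geq2$. Lemma \ref{bounds}(3) now forces $\theta T\leq C'\log T$, which is false for large $T$.
\end{proof}

\section{Proofs of the applications}

\subsection{Maps of small rank}

Since $\cT_g$ is a contractible Stein manifold, every line bundle on it is trivial.

\begin{proof}[Proof of Corollary \ref{fibration}]
Suppose that $d=\dim Y\geq1$. By \cite{BDPP}, $K_Y$ has a singular metric of semipositive curvature. The induced map $f$ from $\cT_g$ to $Y$ is holomorphic off a set of codimension at least $2$. The saturation of $f^*K_Y$ in $\Omega^d_{\cT_g}$ is a $\Gamma$-invariant line bundle; let $s$ generate it. If a local frame $\sigma$ of $f^*K_Y$ maps to $as$, set $\varphi=\log|a|-\log|\sigma|$. This function is independent of $\sigma$ and plurisubharmonic, so it extends to $\cT_g$. Then $(s,\varphi)$ is a semipositive $\Gamma$-tensor of degree $d$, and Theorem \ref{main} applies.
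\end{proof}

\begin{lemma}\label{rank}
Let $\mathcal E$ be a $\Gamma$-equivariant Hermitian holomorphic vector bundle on $\cT_g$, and let $\Theta:T\cT_g\to\mathcal E$ be a nonzero equivariant holomorphic bundle map. Suppose that the curvature satisfies $\langle R^{\mathcal E}(v,\bar v)e,e\rangle\leq0$ for every $v$ and every $e$ in the image of $\Theta$. Then the generic rank $d$ of $\Theta$ exceeds $cg$.
\end{lemma}

\begin{proof}
The saturated image of $\Lambda^d\Theta$ is a line bundle. If $e$ generates it, then $\Lambda^d\Theta=s\otimes e$ for a holomorphic $d$-form $s\neq0$. Curvature decreases in subbundles, so $\varphi=\log|e|$ is plurisubharmonic where $\Theta$ has rank $d$, and hence everywhere. Apply Theorem \ref{main} to $(s,\varphi)$.
\end{proof}

\subsection{Linear representations}

We use the following results about a smooth quasi-projective variety $M$.
\begin{itemize}
\item Every semisimple local system on $M$ has a pluriharmonic metric \cite{Mochizuki}. This gives a Higgs bundle $(E,\Theta)$, with $\Theta$ holomorphic and $\Theta\wedge\Theta=0$, for which
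\[
\langle R^{\End E}(v,\bar v)e,e\rangle=\big|[\Theta_v,e]\big|^2-\big|[\Theta_v^*,e]\big|^2 .
\]
If $\Theta=0$, the local system is unitary.
\item If $V$ is a unitary local system and $H^1(M,V)\neq0$, there is a nonzero holomorphic $1$-form on $M$ with values in $V$ or in its dual \cite{Timmerscheidt}.
\item Let $V$ be irreducible, with determinant of finite order and quasi-unipotent monodromy at infinity. If $H^1(M,\End V)=0$, then $V$ comes from a local system of projective modules over the ring of integers of a number field \cite[Theorem 1.1]{EG}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{linear}]
It suffices to prove both statements for a normal subgroup of finite index. For the second one, this is because a semisimple representation is a summand of the representation induced from its restriction. So we may assume that $\Gamma$ lies in the level $3$ subgroup. Then $M=\cT_g/\Gamma$ is smooth and quasi-projective, with fundamental group $\Gamma$.

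(1) Let $1\leq r\leq\sqrt{cg}$. For a semisimple local system of rank at most $r$, the Higgs field is a map $T\cT_g\to\End E$ of rank at most $cg$. Its values commute, so the curvature condition of Lemma \ref{rank} holds, as observed in \cite{Zuo}. Thus $\Theta=0$ and the local system is unitary. Applied to flat bundles, Lemma \ref{rank} also shows that $H^1(M,V)=0$ for every unitary $V$ of rank at most $cg$. In particular $\Gamma$ has finite abelianisation.

Let $V$ be irreducible of rank at most $r$. By the above, its determinant has finite order and $H^1(M,\End V)=0$. Its monodromy at infinity is quasi-unipotent, by the following standard argument. Since $g\geq6$, every Dehn twist is a boundary twist of a subsurface of genus at least $3$, whose mapping class group is perfect. So the twist is a product of commutators in its centraliser. In the representation of $\Mod_g$ induced from $V$, it therefore has determinant $1$ on each of its generalised eigenspaces, and its eigenvalues are roots of unity. The same then holds for multitwists, and the local monodromies at infinity have powers which are multitwists.

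It follows that $V$ is integral. All its Galois conjugates are irreducible of rank at most $r$, hence unitary. Its image is thus a discrete subgroup of a product of unitary groups, and is finite.

For an arbitrary representation of dimension $r$, we have shown that the semisimplification is trivial on a finite index subgroup $\Gamma'$. The image of $\Gamma'$ is a finitely generated torsion-free nilpotent group. Its abelianisation is finite, by the above applied to $\Gamma'$. So it is trivial.

(2) Let $r\leq cg$. For a semisimple local system of rank $r$, the coefficients of the characteristic polynomial of $\Theta$ are symmetric differentials on $M$ of degrees $1,\dots,r$. They vanish by Theorem \ref{main}, so $\Theta$ is nilpotent. The boundary of the Satake compactification of $M$ has codimension at least $2$. By the Lefschetz theorem \cite{GM}, $M$ therefore contains a smooth complete curve whose fundamental group surjects onto $\Gamma$. The $\GL_r(\CC)$-character variety of $\Gamma$ is a closed subvariety of the character variety of this curve. It lies in the locus where the Higgs field is nilpotent, which is compact because the Hitchin map is proper \cite{Simpson}. A compact affine variety is finite.
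\end{proof}

\begin{thebibliography}{99}
\bibitem{Ahlfors} L. Ahlfors, Some remarks on Teichm\"uller's space of Riemann surfaces, \emph{Ann. of Math.} 74 (1961).
\bibitem{Arapura} D. Arapura, Higgs bundles, integrability, and holomorphic forms, in \emph{Motives, polylogarithms and Hodge theory II}, International Press, 2002.
\bibitem{BS} A. Beilinson and V. Schechtman, Determinant bundles and Virasoro algebras, \emph{Comm. Math. Phys.} 118 (1988).
\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, \emph{J. Algebraic Geom.} 22 (2013).
\bibitem{Buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.
\bibitem{CH} M. Cornalba and J. Harris, Divisor classes associated to families of stable varieties, with applications to the moduli space of curves, \emph{Ann. Sci. \'Ec. Norm. Sup.} 21 (1988).
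\bibitem{EH} M. Ershov and S. He, On finiteness properties of the Johnson filtrations, \emph{Duke Math. J.} 167 (2018).
\bibitem{EG} H. Esnault and M. Groechenig, Cohomologically rigid local systems and integrality, \emph{Selecta Math.} 24 (2018).
\bibitem{FNPT} F. Favale, J. C. Naranjo, G. P. Pirola and S. Torelli, Holomorphic 1-forms on some coverings of the moduli space of curves, arXiv preprint.
\bibitem{FPT} F. Favale, G. P. Pirola and S. Torelli, Holomorphic 1-forms on the moduli space of curves, \emph{Geom. Topol.} 28 (2024).
\bibitem{FH} J. Franks and M. Handel, Triviality of some representations of $\mathrm{MCG}(S_g)$ in $GL(n,\CC)$, $\mathrm{Diff}(S^2)$ and $\mathrm{Homeo}(\mathbb T^2)$, \emph{Proc. Amer. Math. Soc.} 141 (2013).
\bibitem{Funar} L. Funar, Two questions on mapping class groups, \emph{Proc. Amer. Math. Soc.} 139 (2011).
\bibitem{Gomes} J. F. Gomes, The triviality of representations of the Virasoro algebra with vanishing central element and $L_0$ positive, \emph{Phys. Lett. B} 171 (1986).
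\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.
\bibitem{GR} H. Grauert and R. Remmert, Plurisubharmonische Funktionen in komplexen R\"aumen, \emph{Math. Z.} 65 (1956).
\bibitem{Hain} R. Hain, Torelli groups and geometry of moduli spaces of curves, in \emph{Current topics in complex algebraic geometry}, MSRI Publ. 28, 1995.
\bibitem{HM} J. Harris and I. Morrison, \emph{Moduli of curves}, Springer, 1998.
\bibitem{Klingler} B. Klingler, Symmetric differentials, K\"ahler groups and ball quotients, \emph{Invent. Math.} 192 (2013).
\bibitem{Korkmaz} M. Korkmaz, Low-dimensional linear representations of mapping class groups, \emph{J. Topol.} 16 (2023).
\bibitem{Kra} I. Kra, \emph{Automorphic forms and Kleinian groups}, Benjamin, 1972.
\bibitem{LL} A. Landesman and D. Litt, Canonical representations of surface groups, \emph{Ann. of Math.} 199 (2024).
\bibitem{Mirzakhani} M. Mirzakhani, Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus, \emph{J. Differential Geom.} 94 (2013).
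\bibitem{MP} M. Mirzakhani and B. Petri, Lengths of closed geodesics on random surfaces of large genus, \emph{Comment. Math. Helv.} 94 (2019).
\bibitem{Mochizuki} T. Mochizuki, Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, II, \emph{Mem. Amer. Math. Soc.} 185 (2007).
\bibitem{Monk} L. Monk, Benjamini--Schramm convergence and spectra of random hyperbolic surfaces of high genus, \emph{Anal. PDE} 15 (2022).
\bibitem{MS} L. Monk and R. Stan, Spectral convergence of the Dirac operator on typical hyperbolic surfaces of high genus, arXiv preprint, 2023.
\bibitem{Putman} A. Putman, The rational homology of quotients of the curve complex, arXiv:2610.10775.
\bibitem{Schumacher} G. Schumacher, Positivity of relative canonical bundles and applications, \emph{Invent. Math.} 190 (2012).
\bibitem{Simpson} C. Simpson, Moduli of representations of the fundamental group of a smooth projective variety II, \emph{Publ. Math. IH\'ES} 80 (1994).
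\bibitem{Timmerscheidt} K. Timmerscheidt, Mixed Hodge theory for unitary local systems, \emph{J. Reine Angew. Math.} 379 (1987).
\bibitem{Weissauer} R. Weissauer, Vektorwertige Siegelsche Modulformen kleinen Gewichtes, \emph{J. Reine Angew. Math.} 343 (1983).
\bibitem{WolpertPositive} S. Wolpert, On obtaining a positive line bundle from the Weil--Petersson class, \emph{Amer. J. Math.} 107 (1985).
\bibitem{WolpertChern} S. Wolpert, Chern forms and the Riemann tensor for the moduli space of curves, \emph{Invent. Math.} 85 (1986).
\bibitem{WolpertLength} S. Wolpert, Behavior of geodesic-length functions on Teichm\"uller space, \emph{J. Differential Geom.} 79 (2008).
\bibitem{Zuo} K. Zuo, On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications, \emph{Asian J. Math.} 4 (2000).
\end{thebibliography}

\end{document}
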